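\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,breaklinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{subsection}

\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bK}{{\mathbf K}}
\newcommand{\bk}{{\mathbf k}}
\newcommand{\bm}{{\mathbf m}}
\newcommand{\bn}{{\mathbf n}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Lbar}{\overline{L}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\hhat}{{\widehat h}}
\DeclareMathOperator{\acl}{acl}
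\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}

\begin{document}
\title[Dynamical Manin-Mumford for products]{The Dynamical Manin-Mumford and Bogomolov Conjectures for products of arbitrary polarized endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We reduce the Dynamical Manin-Mumford and Dynamical Bogomolov problems for a product of polarized endomorphisms over $\Qbar$ to the same problems for its factors. The factors are arbitrary projective varieties of any dimension. We prove that a subvariety of canonical height zero with preperiodic projections is itself preperiodic, unless it is accounted for by a torsion coset in a torus or in an abelian variety. The proof combines the equidistribution of small points with entropy estimates and a relative, higher dimensional form of Zdunik's rigidity theorem.
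\end{abstract}

\maketitle

\section{Introduction}

Unless stated otherwise, varieties are irreducible and defined over $\Qbar\subset\C$. A \emph{system} of degree $d\ge2$ is a projective variety $X$ with an endomorphism $f$ such that $f^*L\cong L^{\otimes d}$ for some ample line bundle $L$. Products of systems of degree $d$ and their invariant subvarieties are again systems of degree $d$. A subvariety $V\subset X$ is \emph{preperiodic} if there are only finitely many distinct $f^m(V)$. It is \emph{small} if for every $\epsilon>0$ its points of canonical height $\hhat_f<\epsilon$ are Zariski dense. In particular, $V$ is small if its preperiodic points are Zariski dense.

Two definitions describe the influence of algebraic groups. Let $\bK$ be an algebraic closure of $\Qbar(X)$.

\begin{definition}\label{def layer}
The system $X$ has an \emph{affine layer} if there are an automorphism $\varphi$ of $\bK$ extending an iterate of $f^*$, an algebraically closed field $\Qbar\subset\bk\subset\bK$ with $\varphi(\bk)=\bk$, a torus or abelian variety $G$ with an endomorphism $M$, and a point $a\in G(\bK)\setminus G(\bk)$, such that $\varphi(a)-M(a)\in G(\bk)$.
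\end{definition}

So, on a cover of $X$, there is a fiber coordinate $a$ on which an iterate of $f$ acts by $(b,a)\mapsto(f_B(b),M(a)+c(b))$. On $\bP^1$ this singles out the maps conjugate to monomials, to $\pm$Chebyshev polynomials and to Latt\`es maps.

\begin{definition}\label{def group}
A subvariety $V\subset X$ is \emph{of group type} if there exist
\begin{itemize}
\item a system $(Z,F)$ and a morphism $\nu:Z\to X$, generically finite onto its image, with $\nu\circ F=f^k\circ\nu$ for some $k\ge1$;
\item a subvariety $V'\subset Z$ with Zariski dense orbit and with $\nu(V')=f^m(V)$ for some $m\ge0$; and
\item a torus or abelian variety $G$, an isogeny $M$ of $G$ and a dominant rational map $\rho:Z\dashrightarrow G$ with $\rho\circ F=M\circ\rho$,
\end{itemize}
such that $V'$ meets the domain of $\rho$ and is mapped by $\rho$ into a proper torsion coset of $G$.
\end{definition}

A subvariety of group type is never preperiodic, since $V'\ne Z$.

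\subsection{Statement of the main results}

In the next three theorems $(X_i,f_i)$, for $1\le i\le n$, are systems of the same degree, and $\Phi=(f_1,\dots,f_n)$ acts on $X_1\times\cdots\times X_n$. We write $\pr_i$ and $\pr_{i,j}$ for the coordinate projections.

\begin{theorem}\label{main}
Let $V\subset X_1\times\cdots\times X_n$ be a small subvariety such that each $\pr_i(V)$ is preperiodic. Then $V$ is either preperiodic or of group type.
\end{theorem}

There is no restriction on the dimensions, the singularities or the critical orbits of the factors. The condition on the projections is necessary for preperiodicity, and it is automatic when the $X_i$ are curves. Without affine layers we obtain the precise shape of $V$.

\begin{theorem}\label{shape}
Let $V\subset X_1\times\cdots\times X_n$ be a small subvariety which projects onto each factor.
\begin{enumerate}
\item[(i)] If at most one of the $X_i$ has an affine layer, then $V$ is preperiodic.
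\item[(ii)] If none of the $X_i$ has an affine layer, then $V$ is an irreducible component of $\bigcap_{i,j}\pr_{i,j}^{-1}(V_{i,j})$, where the $V_{i,j}=\pr_{i,j}(V)\subset X_i\times X_j$ are preperiodic.
\end{enumerate}
\end{theorem}

Following Ghioca, Tucker and Zhang \cite{GTZ}, we say that $V\subset X$ satisfies the \emph{tangent condition} if it contains a Zariski dense set of smooth preperiodic points $P$ for which $f$ is \'etale along the orbit of $P$ and $T_PV$ is preperiodic under $df$.

\begin{theorem}\label{tangent}
If $V\subset X_1\times\cdots\times X_n$ satisfies the tangent condition and each $\pr_i(V)$ is preperiodic, then $V$ is preperiodic. In particular, if the tangent condition implies preperiodicity in each $X_i$, then it does so in $X_1\times\cdots\times X_n$.
\end{theorem}

We made \'etaleness explicit because it is needed. For the Latt\`es maps attached to $2+i$ and $2-i$, the diagonal of $(\bP^1)^2$ is not preperiodic. Yet at the image of a nonzero point killed by a power of $2-i$, its tangent line eventually becomes horizontal.

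Our results have no content for $n=1$, so they do not settle the conjectures for a single factor. We also work only over $\Qbar$, and with factors of equal degree.

\subsection{Brief history of the two conjectures}

The small subvarieties of tori and of abelian varieties are the torsion cosets, by the theorems of Zhang \cite{Zha95a,Zha98} and Ullmo \cite{Ull}. Zhang \cite{Zha95b,Zha06} conjectured that a small subvariety of any system is preperiodic. Counterexamples coming from complex multiplication were found in \cite{GTZ}, where the tangent condition was proposed as a remedy. They are of group type.

Ghioca, Nguyen and Ye settled the case $X_i=\bP^1$, first for $n=2$ \cite{GNY19} and then for all $n$ \cite{GNY18}. The latter paper is our starting point. For equal degrees over $\Qbar$, Theorems~\ref{shape} and~\ref{tangent} extend its main theorems from $\bP^1$ to arbitrary factors. Uniform versions on $(\bP^1)^n$ were recently obtained by Ji and Yap \cite{JY} and by DeMarco and Mavraki \cite{DM}.

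Much less is known for maps that do not split into one-variable maps. Xie \cite{Xie} treated lifts of Frobenius, and Dujardin, Favre and Ruggiero \cite{DFR} treated a large class of polynomial maps of the plane. Gauthier and Taflin \cite{GT} proved sparsity results in parameter space. For relations between two systems, Yuan and Zhang \cite{YZ17} showed that two polarized endomorphisms of one variety with a dense set of common preperiodic points have the same preperiodic points. Y.~Zhang \cite{YZha} proved that, for nonspecial regular polynomial endomorphisms of $\C^2$, the diagonal is then preperiodic. Ji, Song and Xie \cite{JSX} classified commuting polarized endomorphisms of multiplicatively independent degrees.

\subsection{Preperiodic subvarieties}

Theorem~\ref{shape}(ii) applies to preperiodic subvarieties, and for $X_i=\bP^1$ it gives the description due to Medvedev and Scanlon \cite{MS}. Chatzidakis and Hrushovski \cite{CH} studied invariant subvarieties in higher dimension through the model theory of difference fields. The outline of our argument is borrowed from that subject, especially from Hrushovski's proof of the Manin-Mumford conjecture \cite{Hru}: one proves a modularity statement and then separates trivial geometries from groups. A small subvariety satisfies no given difference equation, so both steps need other tools here. We use no results from model theory.

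\subsection{Plan of the paper}

Section~\ref{sec reduction} reduces Theorems~\ref{main}, \ref{shape}(i) and~\ref{tangent} to a statement about one fibration, Theorem~\ref{technical}. Section~\ref{sec green} collects facts on Green measures and heights. In Section~\ref{sec small} we prove the basic properties of small subvarieties. Section~\ref{sec balanced} contains the rigidity theorem which produces the group. In Section~\ref{sec end} we prove Theorems~\ref{technical} and~\ref{shape}(ii).

\section{Reduction to the case of a primitive fibration}\label{sec reduction}

\subsection{Some reductions}

Our statements are unaffected if we replace the maps by a common iterate, or $V$ by a forward image, and we do so freely. After such a replacement the Zariski closure of the orbit of $V$ is irreducible and invariant. We call it a \emph{hull} of $V$. Its dimension exceeds $\dim V$ exactly when $V$ is not preperiodic.

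Fix an automorphism $\varphi$ of $\bK$ extending $f^*$. A \emph{periodic field} of $X$ is an algebraically closed field $\Qbar\subset\bm\subset\bK$ with $\varphi^k(\bm)=\bm$ for some $k\ge1$. This notion does not depend on $\varphi$. Indeed, $\bm$ has a finite orbit under $\Gal(\bK/\Qbar(X))$, and if some extension of $f^{k*}$ preserves $\bm$, then $\varphi^{-k}$ permutes this orbit.

\begin{lemma}\label{models}
Let $x\in X(\bK)$ be the generic point.
\begin{enumerate}
\item[(a)] A finite extension $K'$ of $\Qbar(X)$ with $\varphi(K')\subset K'$ is the function field of a normal system which is finite over $X$.
\item[(b)] If $\bm$ is a periodic field with $\varphi(\bm)=\bm$, then there is a system $(B,f_B)$ with a generic point $b\in B(\bm)$ such that $\bm$ is algebraic over $\Qbar(b)$ and $f_B(b)=\varphi(b)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), take the normalization of $X$ in $K'$.

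For (b), let $Y$ be the locus of $x$ over $\bm$, let $e=\dim Y$, and let $b$ be the Chow point of $Y$. Let $B$ be the normalization of the locus of $b$ over $\Qbar$. The locus of $x$ over $\Qbar(b)$ has dimension at most $e$, so $\bm$ is algebraic over $\Qbar(b)$. We have $f(Y)=\varphi(Y)$, and comparing degrees gives $f_*Y=d^e\varphi(Y)$. Push-forward of cycles therefore induces a morphism $f_B:B\to B$ with $f_B(b)=\varphi(b)$.

Up to a constant, the degree of the ample Chow bundle $L_B$ on a curve in $B$ is the degree of $L^{e+1}$ on the family of cycles over that curve. Hence $d^ef_B^*L_B\equiv d^{e+1}L_B$. By \cite[Lemma~2.3]{NZ}, $f_B$ is polarized of degree $d$.
\end{proof}

A \emph{fibration} is an equivariant surjection $\pi:X\to B$ of normal systems whose geometric generic fiber is irreducible of positive dimension. It is \emph{primitive} if no periodic field lies strictly between $\bK$ and the algebraic closure $\bk$ of $\Qbar(B)$. The notation $X\times_BY$ always refers to the main component.

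In Lemma~\ref{models}(b) with $\bm\ne\bK$, normalize the locus of $(x,b)$ and take the Stein factorization of its map to $B$. This gives a system $X'$, generically finite over $X$, and a fibration of $X'$ with $\bk=\bm$.

\begin{lemma}\label{transfer}
Let $q:X\to Y$ be an equivariant morphism of systems, and let $V\subset X$. If $q(V)$ is of group type, then so is $V$. The converse holds if $q$ is generically finite on each hull of $V$.
\end{lemma}

\begin{proof}
In Definition~\ref{def group} we may replace $V'$ by any forward image that meets the domain of $\rho$. So we can make $V'$ meet any given dense open subset of $Z$.

Let $Z,V',\rho$ be data for $q(V)$, with $V'$ meeting the locus where $\nu$ is quasi-finite. Choose a subvariety $W\subset X\times Z$, on which $q$ and $\nu$ agree, which projects onto $V'$ and onto a forward image of $V$. A hull of $W$ dominates $Z$, and is therefore generically finite onto its image in $X$. With the pullback of $\rho$, it provides data for $V$. For the converse, replace $\nu$ by $q\circ\nu$.
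\end{proof}

\subsection{A technical result}

We call a fibration \emph{affine} if its base field $\bk$ satisfies the condition of Definition~\ref{def layer}.

\begin{theorem}\label{technical}
Let $\pi:X\to B$ be a primitive fibration and let $Y\to B$ be an equivariant surjection of systems. Let $V\subset X\times_BY$ be a small subvariety which projects onto $X$ and onto $Y$. If $V$ is not preperiodic, then $\pi$ is affine and $V$ is of group type.
\end{theorem}

\subsection{The main results as consequences of the technical result}

\begin{proposition}\label{two factors}
Let $V\subset X\times Y$ be small and project onto both factors. If $V$ is not preperiodic, then $X$ has an affine layer and $V$ is of group type.
\end{proposition}

\begin{proof}
We use induction on $\dim X$. If $\dim X=0$, then $V$ is invariant. Otherwise a maximal periodic field different from $\bK$ gives a generically finite $X'\to X$ and a primitive fibration $X'\to B$. Lift $V$ to $X'\times Y$. The lift is small by Lemma~\ref{amalgam} below, so by Lemma~\ref{transfer} we may assume that $X'=X$.

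Let $V_0$ be the image of $V$ in $B\times Y$. If $V_0$ is not preperiodic, we conclude by induction and Lemma~\ref{transfer}. Otherwise we may assume that $V_0$ is invariant, and Theorem~\ref{technical} applies to $V\subset X\times_BV_0$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{shape}(i)]
We may assume that $V$ projects onto each factor. For Theorem~\ref{shape}(i), we number the factors so that $X_2,\dots,X_n$ have no affine layer.

Use induction on $n$, and let $Y$ be the image of $V$ in $X_1\times\cdots\times X_{n-1}$. If $Y$ is of group type, then so is $V$, by Lemma~\ref{transfer}. Otherwise we may assume that $Y$ is invariant, and we apply Proposition~\ref{two factors} to $V\subset X_n\times Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tangent}]
The tangent condition passes to projections and to forward images, so it suffices to prove the first assertion. Suppose that $V$ is of group type, with data $Z,F,V',\rho,M$. We may assume that $Z$ is normal and $\nu$ is finite.

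No eigenvalue of $M$ is a root of unity. Otherwise an iterate of $F$ would have a nonconstant invariant rational function, which is impossible (see Subsection~\ref{sub green}). Hence the $M$-preperiodic points of $G$ are torsion points.

There is a dense set of smooth points $P\in V'$ at which $Z$ is smooth, $\nu$ is an immersion, $\rho$ is defined, and $\nu(P)$ is as in the tangent condition. Such a point $P$ is preperiodic. Each $F^a$ is an immersion at $P$, and hence a local isomorphism, since it is finite and $Z$ is normal. For suitable $a$ and $b\ge1$, the germ $\sigma=F^{-a}\circ F^{a+b}$ thus fixes $P$ and $T_PV'$. It satisfies $M^a\rho\sigma=M^{a+b}\rho$. So $\rho(P)$ is torsion, and $d\rho(T_PV')$ is an $M$-periodic subspace of $\Lie G$.

We know that $\rho(V')$ lies in a coset of a proper subgroup $H$. The sum of the $M$-periodic subspaces of $\Lie H$ is stable under some power $M^c$. It is therefore contained in $\Lie H_0$, where $H_0$ is the identity component of $\bigcap_{j\ge0}M^{-jc}(H)$. Thus $\rho(V')$ lies in a torsion coset of $H_0$. This coset is preperiodic under $M$, which contradicts the density of the orbit of $V'$.
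\end{proof}

\subsection{Strategy of the proof}

The argument of \cite{GNY18} rests on Levin's finiteness theorem for the local symmetries of a Julia set in $\bP^1$. We work with Jacobians instead.

An entropy count shows that the coordinates of a small subvariety are independent over their common part (Proposition~\ref{modular}). Next, along a small correspondence, the Jacobians of the $n$-th iterates on the two sides are comparable, uniformly in $n$ (Proposition~\ref{jacobian}). If $V$ is not preperiodic, these two facts force the growth of the Jacobian along the fibers of $\pi$ to be the same at two independent points of a fiber. We then say that $\pi$ is balanced. Finally, a balanced primitive fibration is affine (Theorem~\ref{rigidity}).

\section{Green measures and canonical heights}\label{sec green}

\subsection{Green measures}\label{sub green}

Let $(X,f)$ be a system of dimension $N$. Its periodic points are Zariski dense, and $f$ extends to an endomorphism of an ambient projective space \cite{Fak}. The Green current $T\in c_1(L)$ has continuous local potentials and satisfies $f^*T=d\,T$.

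For a subvariety $W$, let $\mu_W$ be the probability measure proportional to $T^{\dim W}\wedge[W]$. Then $f_*\mu_W=\mu_{f(W)}$. By the Chern--Levine--Nirenberg inequality, $\log|r|\in L^1(\mu_W)$ for each nonzero rational function $r$ on $W$, and $\mu_W$ charges no proper analytic subset.

The measure $\mu=\mu_X$ is mixing, satisfies $f^*\mu=d^N\mu$, and is the limit distribution of the preimages of a Lebesgue-typical point (apply \cite{Gue} on a resolution). In particular, $\mu$ does not depend on $L$, and no iterate of $f$ has a nonconstant invariant rational function.

Let $\pi:X\to B$ be a fibration of relative dimension $e$. The measure $\pi^*T_B^{\dim B}\wedge T^e$ is invariant and is dominated by a multiple of $\mu$, so it is proportional to $\mu$. Thus $\mu=\int\mu_{X_b}\,d\mu_B(b)$.

\subsection{Inverse branches}\label{sub branches}

Let $U$ be a coordinate polydisc in the smooth locus of $X$. Let $\cT$ be the set of sequences $t=(g_n)_{n\ge0}$ of holomorphic maps $U\to X$ such that $g_0={\rm id}$, $f\circ g_{n+1}=g_n$, and the diameter of $g_n(U)$ decays exponentially. Giving the weight $d^{-nN}$ to each $n$-th preimage of a general point of $U$ defines a measure $\tau$ on $\cT$.

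Inverse branches contract exponentially along almost every backward orbit. This is due to Briend and Duval \cite{BD} on $\bP^N$, and \cite[Proposition~3.1]{DD} covers our setting. Hence $\tau(\cT)>0$ for every sufficiently small $U$ centered at a $\mu$-typical point.

The measure $\mu|_U\times\tau$ is a restriction of the natural extension of $\mu$. Invariance and the ergodic theorem give the following facts.
\begin{enumerate}
\item[(B1)] For $\psi\ge0$, we have $\int_\cT\int_U\psi\circ g_n\,d\mu\,d\tau\le\int\psi\,d\mu$.
\item[(B2)] Let $U'\subset U$ be open with $\mu(U')>0$. For almost every $t$, we have $g_n(U)\subset U'$ for a set of $n$ of positive density. Hence, for some $c>0$ and infinitely many $n$, at least $c\,d^{nN}$ branches of $f^{-n}$ map $U$ into $U'$.
\end{enumerate}

\subsection{Heights and equidistribution}\label{sub heights}

The canonical height comes from a nef adelic line bundle $\Lbar$. By Zhang's inequalities \cite{Zha95b}, the essential minimum of $\hhat_f$ on a subvariety $W$ lies between $h$ and $(\dim W+1)h$, where $h$ is the normalized height of $W$. So $W$ is small if and only if $\Lbar^{\dim W+1}\cdot W=0$.

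If $W$ is small, Yuan's theorem \cite[Theorem~3.1]{Yua} says that the Galois orbits of a generic sequence in $W$ with heights tending to $0$ converge to $\mu_W$. It follows that \emph{a coordinate projection $W\to W'$ of a small subvariety of a product sends $\mu_W$ to $\mu_{W'}$.}

We may assume that $d$ is a square. An abelian variety with $[\sqrt d]$, and a torus compactified to $(\bP^1)^r$ with the $d$-th power map, are then systems of degree $d$. Their small subvarieties (meeting the group) are the torsion cosets \cite{Zha95a,Zha98}.

\section{Small subvarieties of a product}\label{sec small}

We describe subvarieties by their generic points, taken in a large algebraically closed field $\Omega$. For a tuple $a$ of points of systems, $\acl(a)$ denotes the algebraic closure of $\Qbar(a)$, and $\dim(a/b)$ the transcendence degree of $a$ over $\acl(b)$. Independence means algebraic independence.

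A tuple is \emph{small} if its locus over $\Qbar$ is small. Subtuples of small tuples are small, and so are tuples with invariant locus. Moreover, $(a,b)$ is small if and only if $(f(a),b)$ is small.

\subsection{Fiber products}

\begin{lemma}\label{amalgam}
If $(a,b)$ and $(a,c)$ are small, and $b$ and $c$ are independent over $a$, then $(a,b,c)$ is small.
\end{lemma}

\begin{proof}
Let $S$ and $W$ be the loci of $a$ and $(a,b)$, and put $s=\dim S$ and $e=\dim(b/a)$. After birational modifications, $W\to S$ is flat. Let $\Lbar_a$ and $\Lbar_b$ be the pullbacks of the two canonical bundles.

The Deligne pairing $\Mbar=\langle\Lbar_b,\dots,\Lbar_b\rangle$ is a nef adelic line bundle on $S$, and its height function is the height of the fiber \cite[Chapter~4]{YZ}. Since $W$ is small,
$$\Lbar_a^{s+1}=0\quad\text{and}\quad\Mbar\cdot\Lbar_a^s=\Lbar_b^{e+1}\cdot\Lbar_a^s=0.$$
Fix a rational $t>0$ with $ts\,L_a^{s-1}M<L_a^s$. Let $\Lbar_a(\epsilon)$ be the twist of $\Lbar_a$ which raises heights by $\epsilon$. For every $\epsilon>0$,
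$$\Lbar_a(\epsilon)^{s+1}-(s+1)\,t\,\Lbar_a(\epsilon)^s\cdot\Mbar>0.$$
By the arithmetic Siu inequality (\cite{Yua}, \cite[Chapter~5]{YZ}), $\Lbar_a(\epsilon)-t\Mbar$ is big. Hence $t\,h_{\Mbar}\le h_{\Lbar_a}+\epsilon$ outside a proper closed subset of $S$.

Let $(a_j)$ be a generic sequence in $S$ with heights tending to $0$. The heights of the fibers $W_{a_j}$ tend to $0$, and so do the essential minima of all their components. The same holds for the locus of $(a,c)$. Any dense open subset of the locus of $(a,b,c)$ contains, over $a_j$ for large $j$, a dense open subset of a product of two such components. So it contains points of arbitrarily small height.
\end{proof}

\subsection{Modularity}

The next proof compares two counts, as one does in the theory of Elekes--Szab\'o problems (see \cite{BB}).

\begin{proposition}\label{modular}
If $(a,b)$ is small, then $a$ and $b$ are independent over $\acl(a)\cap\acl(b)$.
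\end{proposition}

\begin{proof}
For a system $(X,f)$, put $\delta_n(x,y)=\max_{0\le j\le n}{\rm dist}(f^jx,f^jy)$. Let $\omega$ be a Fubini--Study form and put $\omega_{[n]}=\sum_{j=0}^nf^{j*}\omega$. We use two estimates for a subvariety $W$ of dimension $k$.
\begin{enumerate}
\item[(E1)] $W$ is covered by at most $C_\epsilon n^kd^{kn}\deg W$ balls of radius $\epsilon$ for $\delta_n$.
\item[(E2)] For each $\gamma>0$ there is $\epsilon>0$ such that every $\delta_n$-ball of radius $3\epsilon$ has $\mu_W$-measure at most $C\exp(\gamma n)\,d^{-kn}$.
\end{enumerate}
The first is Gromov's estimate \cite{Gro03}.

For the second, extend $f$ to a projective space, and cover $W$ by finitely many smooth images of cubes. Yomdin's reparametrization theorem \cite{Yom,Gro87} gives $\epsilon$ such that the integral of $\omega_{[n]}^k$ over the intersection of $W$ with any $\delta_n$-ball of radius $6\epsilon$ is $O(\exp(\gamma n/2))$. On such a ball, $T=d^{-n}f^{n*}T$ has a potential of size $O(d^{-n})$. A cutoff function $\chi=\prod_j\chi_j\circ f^j$, with the $\chi_j$ standard bump functions, satisfies $\pm dd^c\chi\le Cn\,\omega_{[n]}$. Integrating by parts $k$ times against nested cutoffs gives (E2).

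Now let $Y$ be the locus of $b$ over $\acl(a)$, and let $e=\dim Y$. Let $b'$ be a generic point of $Y$ over $\acl(a,b)$. The tuple $(a,b,b')$ is small by Lemma~\ref{amalgam}. Its measure dominates a positive multiple of $T_a^{\dim a}\wedge T_b^e\wedge T_{b'}^e$. The latter is, up to a constant, an average of the measures $\mu_{Y'}\times\mu_{Y'}$, where $Y'$ runs over the specializations of $Y$.

Let $W$ be the locus of $(b,b')$. By (E1) for $Y'$ and the Cauchy--Schwarz inequality,
$$\mu_W\{\delta_n(b,b')\le2\epsilon\}\ge c\,n^{-e}d^{-en}.$$
By (E1) for the locus of $b$, the same set is covered by $O(n^{\dim b}d^{n\dim b})$ balls of radius $3\epsilon$. Since $\gamma$ is arbitrary, (E2) gives $\dim W\le\dim b+e$. In other words, $\dim(b'/b)\le e$.

The locus of $b'$ over $\acl(b)$ contains $Y$, so it equals $Y$. Hence $Y$ is defined over $\acl(b)$ as well as over $\acl(a)$, and so over their intersection.
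\end{proof}

\begin{lemma}\label{coset}
Let $g$ be a point of a torus or an abelian variety. If $(a,g)$ is small, then the locus of $g$ over $\acl(a)$ is a coset of an algebraic subgroup.
\end{lemma}

\begin{proof}
By the preceding proof, it is the locus of $g'$ over $\acl(g)$ for a small pair $(g,g')$. The locus of this pair is a torsion coset.
\end{proof}

\subsection{Jacobians}

Choose a nonzero rational form $\eta$ of top degree on a system $X$, and put
$$\ell_n=\log|f^{n*}\eta/\eta|.$$
This is the $n$-th Birkhoff sum of $\ell_1$. Suppose that a generic point $x$ of $X$ is a coordinate of a small tuple with locus $W$. We then write $\ell_n(x)$ for the pullback of $\ell_n$ to $W(\C)$.

For sequences of functions on $W(\C)$, we write $u_n\approx v_n$ if $u_n-v_n$ is bounded in $L^1(\mu_W)$. By Subsection~\ref{sub heights}, this relation is unaffected when coordinates are added to the small tuple. Up to $\approx$, the sequence $\ell_n$ does not depend on $\eta$.

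\begin{proposition}\label{jacobian}
Let $x$ and $x'$ be generic points of systems $X$ and $X'$. If $(x,x')$ is small and $\acl(x)=\acl(x')$, then $\ell_n(x)\approx\ell_n(x')$.
\end{proposition}

\begin{proof}
Let $W$ be a resolution of the locus of $(x,x')$, of dimension $N$, with projections $p$ and $p'$. After replacing $L$ by a power, we have $T=\omega+dd^c\gamma$, where $\gamma$ is continuous and $\omega$ is the pullback of the Fubini--Study form by a finite map $X\to\bP^N$. Define $\omega'$ on $X'$ in the same way, and put
$$\omega_n=d^{-n}(f^np)^*\omega,\quad\omega_n'=d^{-n}(f'^np')^*\omega',\quad r_n=\omega_n'^N/\omega_n^N,\quad v_n=\log(1+r_n).$$
Clearly $\int v_n\,\omega_n^N\le\int\omega_n'^N=O(1)$.

We have $r_n=\|s'\|^2/\|s\|^2$, where $s$ and $s'$ are the Jacobian sections of the two maps $W\to\bP^N$. Thus $v_n=\log(\|s\|^2+\|s'\|^2)-\log\|s\|^2$. Both terms are plurisubharmonic relative to $Cd^n(\omega_n+\omega_n')+\kappa$, for a fixed K\"ahler form $\kappa$. So $dd^cv_n$ is a difference of two positive closed currents with cohomology class $O(d^n)$. Since $p^*T=\omega_n+d^{-n}dd^c(\gamma\circ f^np)$, we get
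$$\int v_n\,(p^*T^N-\omega_n^N)=d^{-n}\sum_{j=0}^{N-1}\int(\gamma\circ f^np)\,dd^cv_n\wedge p^*T^j\wedge\omega_n^{N-1-j}=O(1).$$

Now $p_*\mu_W=\mu_X$, so $\mu_W\le Cp^*T^N$. Hence $\log^+r_n$ is bounded in $L^1(\mu_W)$. By symmetry, $\log r_n\approx0$.

Finally, $\log(\omega^N/|\eta|^2)$ is integrable for the invariant measure $\mu_X$, and likewise on $X'$. Therefore $\log r_n\approx2\ell_n(x')-2\ell_n(x)$.
\end{proof}

\begin{lemma}\label{hull}
Let $W$ be the locus of a small tuple, with coordinates $x$ and $x'$ that are generic in their systems. If $\ell_n(x)\approx\ell_n(x')$ on $W$, then the same holds on a hull $Z$ of $W$.
\end{lemma}

\begin{proof}
Let $F$ be the product map and $S_n=\ell_n(x)-\ell_n(x')$, so that $\|S_n\|_{L^1(\mu_W)}\le C$. Since $S_n\circ F^m=S_{n+m}-S_m$, we have $\int|S_n|\,d\mu_{F^m(W)}\le2C$ for all $m$ and $n$.

Choose $m_j$ so that the sequence $F^{m_j}(W)$ is generic in $Z$. On each of these varieties pick a sufficiently general point of height less than $1/j$, whose Galois orbit approximates $\mu_{F^{m_j}(W)}$ to within $1/j$. Yuan's theorem on $Z$ shows that $\mu_{F^{m_j}(W)}\to\mu_Z$. The function $|S_n|$ is continuous off a closed $\mu_Z$-null set, so $\int|S_n|\,d\mu_Z\le2C$.
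\end{proof}

\section{Balanced fibrations}\label{sec balanced}

\subsection{Statement of the theorem}

Let $\pi:X\to B$ be a fibration of relative dimension $e$, and let $N=\dim X$. Choose a nonzero rational relative $e$-form $\eta$, and write $f^*\eta=J\eta$. Put
$$\lambda_n=\sum_{j<n}\log|J|\circ f^j,\qquad\text{so that}\qquad\lambda_n(x)\approx\ell_n(x)-\ell_n(\pi x).$$
We say that $\pi$ is \emph{balanced} if $\lambda_n(x)\approx\lambda_n(x')$ for a generic point $(x,x')$ of $X\times_BX$.

\begin{theorem}\label{rigidity}
A balanced primitive fibration is affine.
\end{theorem}

For $\bP^1$ over a point this is a theorem of Zdunik \cite{Zdu}. The proof of the general case takes up the rest of this section.

\subsection{A local invariant connection}

Write $\mu_b=\mu_{X_b}$, and put
$$\beta(b)=\int\log|J|\,d\mu_b,\qquad\theta=\log|J|-\beta\circ\pi.$$
The Green measure of $X\times_BX$ dominates a positive multiple of $\int\mu_b\times\mu_b\,d\mu_B(b)$, and $f_*\mu_b=\mu_{f_B(b)}$. So the Birkhoff sums $S_n\theta$ are bounded in $L^1(\mu)$.

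Apply Koml\'os' theorem to the $L^1$-bounded sequence $-\frac1m\sum_{n\le m}S_n\theta$. The Ces\`aro means of a subsequence converge almost everywhere to a function $u$. By the ergodic theorem,
\begin{equation}\label{coboundary}
\log|J|=u\circ f-u+\beta\circ\pi\qquad\mu\text{-almost everywhere.}
\end{equation}
Take $U$ and $\cT$ as in Subsection~\ref{sub branches}. We arrange that $\pi|_U$ is a coordinate projection and that $\eta$ has no zero or pole on $\overline U$.

\begin{lemma}\label{livsic}
For almost every $t=(g_n)\in\cT$, suitable constant multiples of $g_n^*\eta$ converge to a holomorphic relative form $\eta_t$ without zeros on $U$. Moreover, $u+\log|\eta_t/\eta|$ agrees $\mu$-almost everywhere on $U$ with a function of $\pi$.
\end{lemma}

\begin{proof}
Choose a hypersurface section $\{s=0\}$ containing the singularities of $X$ and of $\pi$, and the zeros and poles of $\eta$ and $J$. The function $\log\|s\|$ is $\mu$-integrable. By (B1) and the Borel--Cantelli lemma, $\|s\|\ge\exp(-o(n))$ on $g_n(U)$ for almost every $t$. So the oscillation of $\log J\circ g_n$ on $U$ decays exponentially. As $g_n^*\eta=g_{n-1}^*\eta/(J\circ g_n)$, the convergence follows.

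By \eqref{coboundary}, the function $u+\log|g_n^*\eta/\eta|-u\circ g_n$ is a function of $\pi$. By Lusin's theorem and (B1),
$$\int_\cT\ \inf_{c\in\mathbb R}\int_U\min(1,|u\circ g_n-c|)\,d\mu\,d\tau\longrightarrow0.$$
So for almost every $t$, along a subsequence, $u\circ g_n$ tends to $0$ in measure modulo constants. The second assertion follows.
\end{proof}

Let $g:U\to U$ be an inverse branch of an iterate of $f$. Following $g$ by $t$ gives an element $t'$ of $\cT$, and $g^*\eta_t$ is a constant multiple of $\eta_{t'}$. The map $t\mapsto t'$ multiplies $\tau$ by a constant. After discarding a null set, we may therefore assume that $\cT$ is stable under these maps and that Lemma~\ref{livsic} holds for all $t\in\cT$.

\begin{lemma}\label{connection}
There is a nonzero meromorphic foliation $\cF$ on $U$, tangent to the fibers of $\pi$ and invariant under all inverse branches $U\to U$, such that $\alpha=d\log(\eta_t/\eta)|_\cF$ is the same for almost all $t$.
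\end{lemma}

\begin{proof}
Let $\cA$ be the real vector space of holomorphic functions on $U$ whose real part is $\mu$-almost everywhere a function of $\pi$. It contains the functions $\log(\eta_t/\eta_{t'})$, and it is stable under composition with inverse branches $U\to U$. The common kernel of $d\pi$ and of all $da$ with $a\in\cA$ is therefore an invariant foliation. If it is nonzero, we take it as $\cF$.

Suppose that it is zero. We show that the foliation by the fibers of $\pi$ will do. Choose $a_1,\dots,a_e\in\cA$ such that the relative form $\xi=da_1\wedge\cdots\wedge da_e$ is not identically zero. For almost every $b$, the measure $\mu_b|_U$ is carried by a level set of $({\rm Re}\,a_1,\dots,{\rm Re}\,a_e)$ in $X_b$. Where $\xi\ne0$, this level set is a totally real submanifold of real dimension $e$.

The measure $\mu_b$ charges no proper complex analytic set, and hence no proper real analytic subset of this submanifold. So each $a\in\cA$ has constant real part on it near the support of $\mu_b$, and the derivatives $\partial a/\partial a_i$ are real there. It follows that $g^*\xi/\xi$ is real $\mu$-almost everywhere, for every branch $g:U\to U$.

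By (B2), for almost every $t$ the sets $g_n(U)$ return infinitely often to a compact subset of $U$ on which $\xi\ne0$. Along these times, constant multiples of $g_n^*\xi$ converge to $\eta_t$. So the values of $\eta_t/\xi$ lie $\mu$-almost everywhere on one real line through $0$. The same is then true of $\eta_t/\eta_{t'}$, whose modulus is almost everywhere a function of $\pi$.

Thus $\eta_t/\eta_{t'}$ takes at most two values on the support of $\mu_b|_U$, for almost every $b$. It is therefore constant on almost every fiber, and so on every fiber.
\end{proof}

For a branch $g:U\to U$ of $f^{-n}$, we have on $g(U)$
\begin{equation}\label{invariance}
f^{n*}\cF=\cF\quad\text{and}\quad\alpha=f^{n*}\alpha+d\log(f^{n*}\eta/\eta)|_\cF.
\end{equation}

\subsection{The connection is algebraic}

Ji and Xie \cite{JX} used the abundance of inverse branches to prove the algebraicity of local maps in dimension one. Here we combine it with an auxiliary polynomial, as in transcendence proofs.

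\begin{lemma}\label{algebraic}
Let $A\in{\rm GL}_{m+1}(\C(X))$ and $A_n=(A\circ f^{n-1})\cdots(A\circ f)A$. Let $\zeta:U\dashrightarrow\bP^m$ be meromorphic. Assume that $\zeta\circ f^n=A_n\zeta$ on $g(U)$ for every $n$ and every branch $g:U\to U$ of $f^{-n}$. Then the Zariski closure of the graph of $\zeta$ has dimension $N$.
\end{lemma}

\begin{proof}
Lift $\zeta$ to a holomorphic map $U\to\C^{m+1}$. Clear denominators so that the entries of $A$ are sections of a power of $L$. Choose a ball $U'\Subset U$ with $\mu(U')>0$ on whose closure $\zeta\ne0$, and let $y_0$ be its center. Let $\cG_n$ be the set of branches of $f^{-n}$ that map $U$ into $U'$. By (B2), we may restrict to an infinite set of $n$ with $\#\cG_n\ge c\,d^{nN}$.

Suppose that the closure has dimension greater than $N$. For large $r$, a dimension count gives a section $P$ of $(L\boxtimes\cO(1))^{\otimes r}$ such that $P(y,\zeta(y))$ is not identically zero and vanishes at $y_0$ to order at least $c\,r^{1+1/N}$. Here and below, $c$ and $C$ do not depend on $r$. Put
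$$P_n(x)=P\bigl(f^n(x),A_n(x)\zeta(x)\bigr).$$
This is a holomorphic section on $U$ of $L^{\otimes q}$, with $q\le Crd^n$. For the canonical metric, $\log\|P_n\|\le O_P(n)$ on compact subsets of $U$.

For a lower bound, choose a compact set $E\subset U$ of positive measure on which $P(y,\zeta(y))\ne0$. The function $\log^+\|A^{-1}\|$ is $\mu$-integrable. So the mean of $\log^+\|A_n^{-1}(g(y))\|$ over $y\in E$ and $g\in\cG_n$ is $O_P(n)$. Since $A_n\zeta$ is proportional to $\zeta\circ f^n$ on $g(U)$, we obtain $\log\|P_n\|\ge-O_P(n)$ at some point of $U'$.

Trivialize $L$ on $U$ and put $v_n=\log|P_n|/(rd^n)$. For $n$ large in terms of $P$, this plurisubharmonic function is at most $C$ on a fixed larger ball, and at least $-C$ at a point of $U'$. The forms $d^{-n}f^{n*}\omega$ have uniformly bounded local potentials. The Chern--Levine--Nirenberg inequality therefore gives
$$\int_{U'}dd^cv_n\wedge(d^{-n}f^{n*}\omega)^{N-1}\le C.$$

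On the other hand, the sets $g(U)$ for $g\in\cG_n$ are disjoint, and $P_n\circ g$ vanishes at $y_0$ to order at least $c\,r^{1+1/N}$. By Lelong's inequality, each $g(U)$ contributes at least $c\,r^{1/N}d^{-nN}$ to the integral. Hence $c\,r^{1/N}\le C$, which fails for large $r$.
\end{proof}

The pair $(\cF,\alpha)$ is encoded by the graph of $\alpha$, which is a subspace of $T_{X/B}\oplus\cO_X$. The map $f$ acts rationally on this bundle by $(v,c)\mapsto(f_*v,\ c-v(\log J))$. By \eqref{invariance}, Lemma~\ref{algebraic} applies to the Pl\"ucker coordinates of the graph.

So $(\cF,\alpha)$ is rational on a finite cover of $X_\C$ to which an iterate of $f$ lifts. The cover, the lift and the pair are defined over a finitely generated extension of $\Qbar$. A general specialization gives such data over $\Qbar$.

Replace $X$ by this cover (Lemma~\ref{models}) and $B$ by the Stein factor. The fields $\bk$ and $\bK$ do not change. We may thus assume that $\cF$ is a nonzero algebraic foliation tangent to the fibers, that $\alpha$ is a rational $1$-form on its leaves, closed along them, and that \eqref{invariance} holds on $X$ with $n=1$.

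\subsection{An orbifold structure}

Call a prime divisor of $X$ \emph{horizontal} if it dominates $B$. Let $r(E)$ be the ramification index of $f$ along $E$.

\begin{lemma}\label{orbifold}
There are numbers $w(E)\in\N\cup\{\infty\}$, indexed by the horizontal prime divisors and almost all equal to $1$, such that
\begin{equation}\label{weights}
w(f(E))=r(E)\,w(E).
\end{equation}
\end{lemma}

\begin{proof}
A divisor $E$ is tangent to $\cF$ if and only if $f(E)$ is. Suppose that infinitely many horizontal divisors are tangent. By Jouanolou's theorem (see \cite{CMS} for arbitrary codimension), $\cF$ then has a nonconstant rational first integral on the geometric generic fiber. The algebraic closure of the field of first integrals is a periodic field strictly between $\bk$ and $\bK$, contrary to primitivity. So the tangent horizontal divisors form a finite, totally invariant set. We give them the weight $\infty$.

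For any other horizontal $E$, consider the rational function
$$c_E=1+\ord_E\eta+\Res_E\alpha$$
on $E$, where the residue is taken along the leaves. It equals $1$ for almost all $E$. By \eqref{invariance}, $c_E=r(E)\cdot c_{f(E)}\circ f$.

If the backward orbit of $E$ is infinite, it contains a divisor with $c=1$. Then $c_E=1/w(E)$ for a positive integer $w(E)$.

If it is finite, then $f^{m*}E=d^mE$ for some $m\ge1$, and so $c_E=d^m\,c_E\circ f^m$. Evaluating at the periodic points of $E$ gives $c_E=0$. We then put $w(E)=\infty$. In all cases \eqref{weights} holds.
\end{proof}

For general $b$, the fiber $X_b$ is normal and inherits the weights. Let $X_b^\circ$ be its smooth locus minus the divisors of weight greater than $1$. Let $\Gamma$ be the quotient of $\pi_1(X_b^\circ)$ by the $w(E)$-th powers of the meridians around the divisors of finite weight. By generic topological triviality, this finitely generated group does not depend on $b$ in a dense open subset $B^\circ$.

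\subsection{The orbifold fundamental group}

The next lemma is modelled on the theorem of Shub, Franks and Gromov on expanding maps \cite{Gro81}. See \cite{MYY} for related results on log Calabi--Yau pairs.

\begin{lemma}\label{nilpotent}
The group $\Gamma$ is infinite and virtually nilpotent.
\end{lemma}

\begin{proof}
Shrink $B^\circ$ if necessary, and pick $b\in B^\circ$ of some period $m$. Put $Y=X_b$, $g=f^m|_Y$ and $q=d^m$. Relation \eqref{weights} says that the horizontal part of the divisor of the relative Jacobian of $f^m$ is $f^{m*}\Delta-\Delta$, where $\Delta=\sum(1-1/w(E))E$. This Jacobian does not vanish identically on $Y$. Restricting to $Y$ shows that \eqref{weights} holds for $g$. By purity, $g^n$ is \'etale over $Y^\circ$, and its monodromy factors through $\Gamma$.

Fix concentric coordinate balls $D'\Subset D''\Subset Y^\circ$ with $\mu_Y(D')>0$. Fix smooth loops $s_1,\dots,s_k$, based at a point $y_0$, which generate $\pi_1(Y^\circ)$. Move the loops by a smooth family of diffeomorphisms close to the identity, chosen so that the position of each point of each loop is a submersive function of the parameter.

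By the Cauchy--Schwarz inequality, the total length of all lifts of the loops under $g^n$ is, on average over the family, at most
$$Cq^{ne/2}\Bigl(\int_Yg^n_*\omega\wedge\omega^{e-1}\Bigr)^{1/2}=C'q^{ne-n/2}.$$
So for each large $n$ we may place the loops so that this bound holds, up to a constant, and so that $g^{-n}(y_0)$ has at least $c\,q^{ne}$ points in $D'$. Averaging over radii, we find a ball $D$ between $D'$ and $D''$ whose boundary meets $O(q^{ne-n/2})$ of the lifts.

Fix $y_1\in g^{-n}(y_0)\cap D$. For $y\in g^{-n}(y_0)\cap D$, join $y_1$ to $y$ inside $D\cap g^{-n}(Y^\circ)$. Let $\gamma_y\in\Gamma$ be the class of the image of this path under $g^n$. It does not depend on the path, because the divisors meeting $D$ have weight $1$, and by \eqref{weights} their meridians map to trivial elements of $\Gamma$. The $\gamma_y$ are distinct, since the monodromy of $\gamma_y$ sends $y_1$ to $y$. If a lift of $s_i$ runs inside $D$ from $y$ to $y'$, then $\gamma_{y'}=\gamma_ys_i$.

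The set $A_n$ of all $\gamma_y$ therefore satisfies
$$c\,q^{ne}\le\#A_n\le q^{ne}\quad\text{and}\quad\#(A_ns_i\setminus A_n)\le Cq^{-n/2}\,\#A_n.$$
In particular, $\Gamma$ is infinite. By the isoperimetric inequality of \cite{CSC}, the ball of radius $c\,q^{n/2}$ in $\Gamma$ has at most $2q^{ne}$ elements. So $\Gamma$ has polynomial growth, and it is virtually nilpotent by \cite{Gro81}.
\end{proof}

\subsection{End of the proof of Theorem~\ref{rigidity}}

Now let $Y$ be the generic fiber of $\pi$ over $\bk$. By Lemma~\ref{nilpotent}, $\Gamma$ has a nilpotent subgroup of some finite index $k$. Consider the extensions of $\bk(Y)$ of degree at most $k$ whose ramification indices over each $E$ divide $w(E)$. There are finitely many of them. Let $K'$ be their compositum. By \eqref{weights}, $\varphi(K')\subset K'$.

Let $Y'$ be the smooth locus of the normalization of $Y$ in $K'$, minus the divisors lying over those of infinite weight. The field $K'$ corresponds to an infinite, finitely generated nilpotent subgroup of $\Gamma$, and this subgroup has infinite abelianization. Hence $b_1(Y')>0$. By the weight filtration on $H^1(Y')$, one of the following holds.

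\emph{Case 1: $Y'$ has a nonconstant unit.} The map $\varphi$ preserves the finitely generated free abelian group $\cO(Y')^*/\bk^*$, because the set of divisors of infinite weight is totally invariant. A basis of this group defines a point $a$ of a torus as in Definition~\ref{def layer}.

\emph{Case 2: a smooth projective model of $Y'$ has a nonzero Albanese variety $A$.} Let $a\in A(K')$ be the Albanese map. Its universal property gives $\varphi(a)=M(a)+c$, where $M:A\to\varphi(A)$ is an isogeny and $c$ is defined over $\bk$. It remains to see that $A$ descends to $\Qbar$, since then $M$ descends too.

We may assume that $\dim B>0$. Let $h(A)$ be the stable Faltings height of $A$ over the function field of $(B,L_B)$, that is, the normalized degree of the Hodge bundle against $L_B^{\dim B-1}$. In characteristic zero it is invariant under isogenies, and it vanishes only if $A$ is constant (see \cite[Chapter~V]{FC}). The projection formula gives $h(\varphi(A))=d\cdot h(A)$. Hence $h(A)=0$, and $A$ is constant.\qed

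\section{Conclusion of the proof}\label{sec end}

Until Subsection~\ref{sub shape}, $\pi:X\to B$ is a primitive fibration of relative dimension $e$, with fields $\bk\subset\bK$. On the fiber power of $X$ over $B$ we have
\begin{equation}\label{additive}
\ell_n(x_1,\dots,x_r)\approx\ell_n(b)+\lambda_n(x_1)+\cdots+\lambda_n(x_r),
\end{equation}
as one sees by taking the wedge product of relative forms with a top form on $B$.

\subsection{The fibration must be balanced}

\begin{lemma}\label{criterion}
Let $(x,x')$ be a small pair of generic points of $X$ with $\pi(x)=\pi(x')$ and $x'\notin\acl(x)$. If $\lambda_n(x)\approx\lambda_n(x')$, then $\pi$ is balanced.
\end{lemma}

\begin{proof}
By Lemma~\ref{hull}, we may replace the locus of $(x,x')$ by a hull. Then $\acl(x)\cap\acl(x')$ is a periodic field of $X$. It contains $\bk$ and differs from $\bK$, so it equals $\bk$. By Proposition~\ref{modular}, $(x,x')$ is generic in $X\times_BX$.
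\end{proof}

A \emph{marked point} is a $\bk$-embedding $x:\bK\to\Omega$. We use the same letter for the resulting generic point of $X$.

\begin{lemma}\label{minimal}
Assume that $\pi$ is not balanced. Let $(x,z)$ be small, with $x$ generic in $X$ and $\pi(x)\in\acl(z)$. Then either $x\in\acl(z)$, or $x$ and $z$ are independent over $\pi(x)$.
\end{lemma}

\begin{proof}
Identify $\bK$ with $\acl(x)$. Call an algebraically closed field $\bk\subset\bm\subset\bK$ \emph{small} if two marked points which agree on $\bm$, and are independent over it, form a small pair. This property is preserved by $\varphi^{\pm1}$. By Lemma~\ref{amalgam} and Proposition~\ref{modular}, the field $\acl(x)\cap\acl(z)$ is small. So it suffices to show that $\bk$ and $\bK$ are the only small fields.

Let $\bm$ and $\bn$ be small. Choose marked points $x_1$ and $x_2$ which agree with $x$ on $\bm$ and on $\bn$ respectively, and are otherwise as independent as possible. Then $(x,x_1,x_2)$ is small. We have
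$$\acl(x)\cap\acl(x_1,x_2)=\bm\vee\bn\quad\text{and}\quad\acl(x_1)\cap\acl(x_2)=\bm\cap\bn,$$
where $\vee$ denotes the algebraic closure of the compositum. So $\bm\vee\bn$ and $\bm\cap\bn$ are small. By Proposition~\ref{modular}, $\bm$ and $\bn$ are independent over $\bm\cap\bn$.

Suppose that $\bm_0\ne\bK$ is a minimal small field strictly containing $\bk$, and put $\bm_j=\varphi^j(\bm_0)$. These fields are distinct, by primitivity. By minimality, each $\bm_j$ is either contained in a given small field or independent of it over $\bk$.

Let $r$ be least with $\bm_r\subset\bm_0\vee\cdots\vee\bm_{r-1}$. This join is stable under $\varphi$, so it equals $\bK$. Put $\bn=\bm_1\vee\cdots\vee\bm_{r-1}$. Each of $\bm_0$ and $\bm_r$ is then independent of $\bn$ over $\bk$, and its join with $\bn$ is $\bK$.

Let $\bm\in\{\bm_0,\bm_r\}$, and let $p$ and $q$ be marked points that are independent over $\bk$. There is a marked point $y$ which agrees with $p$ on $\bm$ and with $q$ on $\bn$. Counting dimensions shows that $p$ and $y$ are independent over $y(\bm)$, that $q$ and $y$ are independent over $y(\bn)$, and that $p$ and $q$ are independent over $y$. Hence $(p,q,y)$ is small.

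We use this construction twice. Take a marked point $q$ independent of $x$ over $\bk$. Take $p$ agreeing with $x$ on $\bn$ and independent of $(x,q)$ over $\bn$. Let $y$ agree with $x$ on $\bm_0$ and with $q$ on $\bn$. Then $y$ and $p$ are independent over $\bk$. Let $x'$ agree with $y$ on $\bm_r$ and with $p$ on $\bn$. By Lemma~\ref{amalgam}, the tuple $(x,q,p,y,x')$ is small.

By construction,
$$\acl(x,q)=\acl(\bn,y,q)=\acl(x',q).$$
So $(x,q)$ and $(x',q)$ are both generic in $X\times_BX$. Proposition~\ref{jacobian} and \eqref{additive} give $\lambda_n(x)\approx\lambda_n(x')$.

Finally, $\acl(x)\cap\acl(y)=y(\bm_0)$ does not contain $y(\bm_r)$, so $x'\notin\acl(x)$. By Lemma~\ref{criterion}, $\pi$ is balanced, a contradiction.
\end{proof}

\begin{proposition}\label{must}
Under the hypotheses of Theorem~\ref{technical}, if $V$ is not preperiodic, then $\pi$ is balanced.
\end{proposition}

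\begin{proof}
Suppose that $\pi$ is not balanced, and let $(x,y)$ be generic in $V$. As $V\ne X\times_BY$, Lemma~\ref{minimal} gives $x\in\acl(y)$.

Let $\psi$ be an automorphism of $\acl(y)$ with $\psi(y)=f_Y(y)$. Fix $m>\dim Y$, and put $x_j=f^{m-j}(\psi^jx)$ for $0\le j\le m$. These are generic points of $X$ over a single point $b$ of $B$. They lie in $\acl(y)$, and together they form a small tuple by Lemma~\ref{amalgam}. They cannot be independent over $b$.

Take a minimal dependent subset and call its elements $z_1,\dots,z_r$. By Lemma~\ref{minimal}, each $z_i$ is algebraic over the others.

Suppose that $r\ge3$. Apply Proposition~\ref{jacobian} to the generic points $(z_1,z_3,\dots,z_r)$ and $(z_2,z_3,\dots,z_r)$ of the $(r-1)$-th fiber power. By \eqref{additive}, $\lambda_n(z_1)\approx\lambda_n(z_2)$. Since $z_1$ and $z_2$ are independent over $b$, the fibration is balanced, a contradiction.

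So $r=2$, which means that $\acl(x)$ is a periodic field of $Y$. After iteration, Lemma~\ref{models}(b) gives a generic point $y_1$ of a system such that $\acl(y_1)=\acl(x)$ and the locus of $(y,y_1)$ is invariant. The tuple $(x,y,y_1)$ is small, and $\ell_n(x)\approx\ell_n(y_1)$ by Proposition~\ref{jacobian}.

Replace this tuple by a generic point of a hull of its locus. The relation persists, by Lemma~\ref{hull}. Since $V$ is not preperiodic, we now have $x\notin\acl(y,y_1)$. Let $x'$ be an independent conjugate of $x$ over $\acl(y,y_1)$. Then $\pi(x')=\pi(x)$ and $\ell_n(x)\approx\ell_n(y_1)\approx\ell_n(x')$. By Lemma~\ref{criterion}, $\pi$ is balanced, again a contradiction.
\end{proof}

\subsection{Construction of the map to a group}

\begin{proof}[Proof of Theorem~\ref{technical}]
By Proposition~\ref{must} and Theorem~\ref{rigidity}, $\pi$ is affine. Let $G$, $M$, $a$ and $\varphi$ be as in Definition~\ref{def layer}. By primitivity, $\bK$ is algebraic over $\bk(a)$.

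Put $Z_0=X\times_BY$. For a generic point $(x,y)$ of a hull of $V$, the field $\acl(x)\cap\acl(y)$ is periodic. It is not $\bK$, because the hull has dimension greater than $\dim Y$. So it is $\bk$, and by Proposition~\ref{modular} the orbit of $V$ is dense in $Z_0$.

\emph{Step 1: differences are small.} Let $p$ and $v$ be marked points that are independent over $\bk$, and put $g=p(a)-v(a)\in G(\Omega)$. After translating $a$ by a $\bk$-point and shrinking $G$, we may assume that the locus of $g$ generates $G$.

Let $\varphi$ act on both marked points. Then $\varphi(g)=M(g)$. By Lemma~\ref{models}(a), $\Qbar(p,v,g)$ is the function field of a system, and $g$ is an equivariant rational map on it. No iterate of this system has a nonconstant invariant function, so $M^k-1$ is an isogeny for all $k\ge1$. Hence $g$ takes torsion values at the periodic points where it is defined. Thus $(p,v,g)$ is small.

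\emph{Step 2: a map vanishing on $V$.} Let $(v,y)$ be generic in $V$, and mark $v$. Let $p$ be a marked point independent of $(v,y)$ over $\bk$, so that $(p,y)$ is generic in $Z_0$. By Lemma~\ref{amalgam}, $(p,v,y,g)$ is small. By Lemma~\ref{coset}, the locus of $g$ over $\acl(p,y)$ is a coset of a subgroup $H$, with $\dim H=\dim(v/y)<e$.

Let $\bar g$ and $\bar a$ be the images of $g$ and $a$ in $G/H$. The point $\bar g=p(\bar a)-v(\bar a)$ is defined over $\acl(p,y)$. So $v(\bar a)$ is defined over $\acl(p,y)\cap\acl(v,y)=\acl(y)$. Since $\dim(p(a)/y)=e>\dim H$, the point $\bar g$ is not constant. Viewed as a map on a cover of $Z_0$, it vanishes when $p$ is specialized to $v$.

\emph{Step 3: making it equivariant.} In this step we use only tori if $G$ is a torus, and only abelian varieties otherwise. Let $\cS$ be the collection of all points $s$ of such groups $G'$ for which
$$s\in G'(\acl p)+G'(\acl y)\quad\text{and}\quad(p,y,s)\text{ is small}.$$
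It contains $\bar g$ and the torsion points. It is stable under homomorphisms, products and division, and hence under passing to a subgroup that contains the point. It is also stable under the absolute Galois group of $K=\Qbar(p,y)$, and under any extension $\varphi$ of the pullback by the map of $Z_0$.

The locus of each $s\in\cS$ is a torsion coset. Choose $s\in\cS$, generic in a group $G'$ of the largest possible dimension. Then every $s'\in\cS$ has a positive multiple of the form $\chi(s)$, with $\chi$ a homomorphism.

Let $K'$ be the fixed field of those automorphisms over $K$ which fix all elements of $\cS$ modulo torsion. Then $K'\subset K(s)$, and every element of $\cS$ has a positive multiple defined over $K'$. Also $\varphi(K')\subset K'$, because $\sigma\mapsto\varphi^{-1}\sigma\varphi$ maps $\Gal(\overline K/K')$ into itself. By Lemma~\ref{models}(a), $K'$ is the function field of a normal system $(Z,F)$ which is finite over $Z_0$.

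We may take $s$ to be defined over $K'$, and among such choices we take one with $\Qbar(s)$ maximal. The locus of $(s,\varphi(s))$ is a torsion coset which is finite over $G'$. By maximality it is a graph, so $\varphi(s)=M'(s)+c$ with $M'$ an isogeny and $c$ torsion. As in Step~1, $M'-1$ is an isogeny. After a torsion translation we have $c=0$. So $s$ defines a dominant rational map $\rho:Z\dashrightarrow G'$ with $\rho\circ F=M'\circ\rho$.

It remains to define $V'$. Choose compatible finite covers $\widehat X$, $\widehat Y$ and $\widehat B$ over which the summands of $s$ and of $\bar g$ are defined. Then $\widehat Z=\widehat X\times_{\widehat B}\widehat Y$ dominates $Z$. The marking of $v$ determines a lift $\widehat V\subset\widehat Z$ of $V$.

Since $V$ dominates $X$ and $Y$, the variety $\widehat Z$ is smooth and \'etale over $Z_0$ near the generic point of $\widehat V$. The maps $s$ and $\bar g$ are regular there, and $\bar g$ vanishes on $\widehat V$. Let $V'$ be the image of $\widehat V$ in $Z$. By \'etale descent, $\rho$ is regular at the generic point of $V'$.

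A positive multiple of $\bar g$ equals $\chi(s)$ with $\chi\ne0$, so $\rho(V')\subset\ker\chi$. Finally, the orbit of $V'$ is dense in $Z$, because that of $V$ is dense in $Z_0$. Thus $V$ is of group type.
\end{proof}

\subsection{The shape of the subvariety}\label{sub shape}

\begin{proof}[Proof of Theorem~\ref{shape}(ii)]
Let $(x_1,\dots,x_n)$ be generic in $V$. By part (i), a forward image of $V$ is a system for an iterate of $\Phi$, and the fields $\acl(x_i)$ are among its periodic fields.

By Lemma~\ref{models}(b) and Proposition~\ref{modular}, any two periodic fields are independent over their intersection. So the periodic fields form a modular lattice of finite length. We claim that this lattice is distributive.

For a periodic field $\bm$, let $\ell(\bm)$ be the sequence $(\ell_j(b))_j$, with $b$ as in Lemma~\ref{models}(b). It is well defined up to $\approx$, by Proposition~\ref{jacobian}. As in \eqref{additive},
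\begin{equation}\label{valuation}
\ell(\bm\vee\bn)-\ell(\bn)\approx\ell(\bm)-\ell(\bm\cap\bn).
\end{equation}

A prime interval of the lattice is realized by a primitive fibration, and we call the interval balanced if this fibration is. Two embeddings which agree on $\bn$ and are independent over it restrict to embeddings of $\bm$ that are independent over $\bm\cap\bn$. So by \eqref{valuation}, a prime interval $[\bn,\bm\vee\bn]$ is balanced if and only if $[\bm\cap\bn,\bm]$ is balanced.

By the Jordan--H\"older theorem for modular lattices, every prime interval is linked by a chain of such transpositions to a prime interval inside some $\acl(x_i)$. By Theorem~\ref{rigidity} and our hypothesis, no prime interval is balanced.

A modular lattice of finite length which is not distributive contains three distinct elements $\bm_1,\bm_2,\bm_3$ that cover an element $\bk_0$ and are covered by an element $\bk_1$. By \eqref{valuation},
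$$\ell(\bk_1)-\ell(\bm_2)\approx\ell(\bm_1)-\ell(\bk_0)\approx\ell(\bk_1)-\ell(\bm_3)\approx\ell(\bm_2)-\ell(\bk_0).$$
The last expression depends only on $\bm_2$, so $[\bm_2,\bk_1]$ is balanced. This contradiction proves the claim.

Put $\bK_i=\acl(x_1,\dots,x_i)$. The fields $\acl(x_i)$ and $\bK_{i-1}$ are independent over their intersection. By distributivity, this intersection is $\bigvee_{j<i}\bigl(\acl(x_i)\cap\acl(x_j)\bigr)$.

A tangent vector to $\bigcap\pr_{i,j}^{-1}(V_{i,j})$ at the generic point of $V$ gives derivations of the fields $\acl(x_i)$ which agree on their pairwise intersections. By induction on $i$, they glue to a derivation of $\bK_n$. So the vector is tangent to $V$, and $V$ is an irreducible component of the intersection.
\end{proof}

\end{document}
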